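\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathsf M}
\newcommand{\Xo}{\mathcal X^\circ}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\begin{document}
\title{Diffusive motion of the jam front and many-lane limit\\ for asymmetric exclusion processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An asymmetric exclusion process in dimension $d\ge2$ that is empty far upstream and full far downstream forms a jam. The front of the jam is a hypersurface, which does not move under hyperbolic scaling. We prove two results, with periodic boundary conditions along the front. \textit{(i)} For every weakly irreducible finite-range kernel with nonzero drift, the front converges under diffusive scaling to the solution of $\partial_tu=\dv\sigma(\nabla u)$, where $\sigma$ is a maximal monotone graph determined by the kernel. The proof needs no reversibility, no gradient condition and no formula for the stationary fronts. \textit{(ii)} For a multilane process with $n$ lanes of length $N$, where $1\ll n\ll N$, the density obeys a conservation law with a total variation term. This identifies the singular limit conjectured by Amir, Bahadoran, Busani and Saada.
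\end{abstract}

\section{Introduction}

The exclusion process on $\Z^d$ with drift $m\ne0$ is a basic model of driven transport and of traffic flow. Under hyperbolic scaling, its density converges (\cite{Re}) to the entropy solution of
\begin{equation}\label{euler}
\partial_t\rho+m\cdot\nabla[\rho(1-\rho)]=0 .
\end{equation}
Suppose that the density is $0$ far upstream and $1$ far downstream. On each line parallel to $m$, the solution of \eqref{euler} then settles into a standing shock from $0$ to $1$. These shocks form a hypersurface, which we call the \emph{front} of the jam. Every graph transverse to $m$ gives a stationary entropy solution, so \eqref{euler} says nothing about the later evolution. For $d=1$ the front is a point, described by the blocking measures of \cite{BM}. For $d\ge2$, particles can slide along the front and change its shape. Even the microscopic stationary states of a flat front are unknown in general: the explicit ones are product measures, which exist for special kernels and orientations (\cite{BL}).

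Multilane exclusion processes were studied by Amir, Bahadoran, Busani and Saada \cite{ABBS1,ABBS2} as a step from dimension one towards dimension two. For a fixed number $n$ of lanes, they derived a scalar conservation law for the total density. When lane changes are biased, the lanes fill one after another, and the total density is the height of a front. In \cite[Section 4.2]{ABBS2} they let $n\to\infty$ in the Riemann problem, after the hydrodynamic limit, and found a limit that is not given by a scalar conservation law. They conjectured that for general data, when $n\to\infty$ and $n/N\to0$, where $N$ is the scaling parameter, the particle system follows a singular evolution. They left its form open.

Several works deal with asymmetric systems beyond the hyperbolic scale. Diffusive limits are known for small perturbations of a constant density when $d\ge3$ (\cite{EMY}), and for profiles that are constant along the drift (\cite{BKL,LSV}). In these situations the local equilibria are product measures. Nonlinear parabolic equations for interfaces have been derived for reversible dynamics, notably in \cite{FS}, where the local equilibria are gradient Gibbs measures. Hydrodynamics without explicit invariant measures was obtained in \cite{BGRS}, in one dimension and on the hyperbolic scale. In the physics literature, shock fronts in two dimensions were studied in \cite{ACJL}, and slope-dependent surface currents were proposed in \cite{KPS} as a mechanism of relaxation out of equilibrium. To our knowledge, no macroscopic law of motion has been proved for the front of a general asymmetric exclusion process.

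Our first main result (Theorem \ref{thm:hydro}) gives such a law, for all weakly irreducible finite-range kernels with $m\neq0$ and all $d\ge2$. At times of order $N^2$ the occupied region is the subgraph of a deterministic function $u$, and
\begin{equation}\label{pde-intro}
\partial_tu=\dv\sigma(\nabla u).
\end{equation}
Here $-\sigma(s)$ is the current carried by stationary fronts of slope $s$. We show that this current-slope relation is monotone (Theorem \ref{thm:mono}). It must be treated as a graph: for multilane models it jumps at slope $0$, and for totally asymmetric models it vanishes on an interval.

Our second main result (Theorem \ref{thm:many}) proves the many-lane conjecture on a ring, provided that lane changes are not too slow. If $F(u)$ is the maximal current of the lane at relative height $u$, the limit is the entropy solution of
\begin{equation}\label{tv-intro}
\partial_tu+\frac12\partial_xF(u)=\frac12\partial_x\Big(F(u)\frac{\partial_xu}{|\partial_xu|}\Big).
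\end{equation}
The right-hand side is a weighted total variation flow, of the kind studied in \cite{GMP}. It comes from the jump of $\sigma$ at slope $0$.

Let us describe the proof. The front occupies a vanishing fraction of the volume, so we normalize local averages by the area of the front. Their limits are infinite stationary measures, which we call stationary intensities. A version of Holley's free energy argument \cite{Ho} bounds the entropy dissipation of such a measure by its projected area. This bounds the total jump rate. It also shows that the part of the measure without projected area only transports mass along $m$. The remaining part consists of fronts that are flat at large scales. We couple two of them as in \cite{Li,Re}. Discrepancies cannot be created where the two fronts cross, and this gives monotonicity. Finally, we compare the microscopic balance of potential energy with the macroscopic one, and we identify the current by Minty's monotonicity method, in the form given by Fitzpatrick's function \cite{Fi}. No two-block estimate and no classification of stationary fronts is needed.

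Section \ref{sec:model} introduces the model and the stationary intensities. The hydrodynamic limit is stated in Section \ref{sec:results}. Section \ref{sec:ex} contains examples and the many-lane limit. The proofs occupy Sections \ref{sec:p1} to \ref{sec:p4}.

\section{The exclusion process and its stationary fronts}\label{sec:model}

\subsection{The model}
Let $d\ge2$ and $\mathcal X=\{0,1\}^{\Z^d}$. We write $\tau_X$ for the shifts and $\eta^{X,Y}$ for the configuration $\eta$ with the values at $X$ and $Y$ exchanged. The exclusion process has semigroup $P_t$ and generator
\[
LG(\eta)=\sum_{X,z}p(z)\,j_z(\tau_X\eta)\,[G(\eta^{X,X+z})-G(\eta)],\qquad j_z(\eta)=\eta(0)(1-\eta(z)).
\]
\begin{assumption}\label{ass}
The function $p:\Z^d\setminus\{0\}\to[0,\infty)$ has finite support, this support generates the group $\Z^d$, and $m=\sum_zzp(z)\ne0$.
\end{assumption}
We fix linear coordinates $X\mapsto(x(X),y(X))\in\R^{d-1}\times\R$, with determinant $\pm1$, in which $m=(0,-1)$. Thus the drift points downwards. The microscopic current is $j=\sum_zp(z)\,z\,j_z$.

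\subsection{Stationary intensities}
Let $\Xo$ be $\mathcal X$ without the two constant configurations. It is locally compact. A local function is called \emph{null} if it vanishes at both constant configurations. Examples are $j$, every $LG$ with $G$ local, and the \emph{activity}
\[
\alpha(\eta)=\sum_{i=1}^d|\eta(e_i)-\eta(0)| .
\]
Null functions have compact support in $\Xo$, and each is dominated by a finite sum of shifts of $\alpha$. Hence a family of shift-invariant measures $\mu$ on $\Xo$ with bounded $\mu(\alpha)$ is relatively compact in the vague topology.

\begin{definition}
A \emph{stationary intensity} is a shift-invariant measure $\mu$ on $\Xo$, possibly infinite, such that $\mu(\alpha)<\infty$ and $\mu(LG)=0$ for every null function $G$.
\end{definition}

\begin{remark}\label{rk:core}
(i) The identity $\mu(LG)=0$ extends to all local $G$. Indeed $G$ is a null function plus an affine function of $\eta(0)$, and $\mu(L\eta(0))=0$ by shift invariance.

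(ii) The identity is equivalent to $\mu P_t=\mu$. Let $\delta_G(X)$ be the oscillation of $G$ in the variable $\eta(X)$. If $G$ is continuous and vanishes at the constant configurations, then $\mu|G|\le C\mu(\alpha)\sum|X|\delta_G(X)$ and $\mu|LG|\le C\mu(\alpha)\sum\delta_G(X)$. For null $G$, $\delta_{P_tG}$ decays exponentially. So $P_tG$ can be approximated by null functions for both bounds, and $\frac d{dt}\mu(P_tG)=\mu(LP_tG)$.
\end{remark}

The typical example is the sum of all vertical translates of the law of a stationary flat front. To a stationary intensity we attach
\[
A=\mu(\alpha),\qquad \nu(z)=\mu(\eta(0)-\eta(z)),\qquad Q=\mu(j).
\]
By shift invariance $\nu$ is additive, so it extends to a linear form on $\R^d$. In coordinates we write
\[
\nu=a\,y-b\cdot x,\qquad Q=(q,r)\in\R^{d-1}\times\R .
\]
One should think of $\nu$ as the normal to the front and of $a=-\nu(m)$ as its projected area.

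\begin{proposition}\label{prop:ent}
Let $\mu$ be a stationary intensity.

(i) We have $a\ge0$. If $E$ is a cylinder event that contains neither constant configuration, and $E^{X,X+z}$ is its image under the exchange of $X$ and $X+z$, then
\begin{equation}\label{hell}
p(z)\Big(\sqrt{\mu(E)}-\sqrt{\mu(E^{X,X+z})}\Big)^2\le2a .
\end{equation}
This holds for every finitely supported $p$, with $a=-\nu(m)$.

(ii) With a constant $C$ that does not depend on $\mu$,
\begin{equation}\label{cone}
|\nu|^2+\Big|Q-\frac{A}{2d}\,m\Big|^2\le C\,aA .
\end{equation}
\end{proposition}
In coordinates, \eqref{cone} implies
\begin{equation}\label{cone2}
|b|^2+|q|^2\le C\,aA,\qquad -r\ge\frac A{4d}-Ca .
\end{equation}

Let $\mathcal I$ be the $\sigma$-field of shift-invariant sets $B$ such that $P_t\one_B=\one_B$ $\mu$-a.e.\ for all $t$. For $B\in\mathcal I$, the measure $\one_B\mu$ is a stationary intensity. Its normal and its current are measures in $B$. We denote by $\nu_\eta$ and $Q_\eta$ their densities on $\mathcal I$ with respect to the finite measure $B\mapsto\mu(\alpha\one_B)$, which has the same null sets as $\mu$. We define $a_\eta,b_\eta,q_\eta,r_\eta$ accordingly. For $A=1$, inequality \eqref{cone} defines a closed convex set. All averages of $(\nu_\eta,Q_\eta)$ lie in this set, hence so does $(\nu_\eta,Q_\eta)$ for a.e.\ $\eta$. In particular
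\begin{equation}\label{rain}
b_\eta=q_\eta=0\quad\text{and}\quad r_\eta<0\qquad\text{a.e.\ on }\{a_\eta=0\}.
\end{equation}
On $\{a_\eta>0\}$ we define the \emph{slope} $s_\eta=b_\eta/a_\eta$ and the \emph{reversed current} $w_\eta=-q_\eta/a_\eta$.

\begin{theorem}\label{thm:mono}
Let $\mu$ and $\mu'$ be stationary intensities.

(i) The current is tangent to the front: $\nu_\eta(Q_\eta)=0$ for $\mu$-a.e.\ $\eta$.

(ii) For $\mu\otimes\mu'$-a.e.\ $(\eta,\eta')$ with $a_\eta>0$ and $a_{\eta'}>0$, we have $(s_\eta-s_{\eta'})\cdot(w_\eta-w_{\eta'})\ge0$.
\end{theorem}

Let $\mathcal S\subset\R^{d-1}\times\R^{d-1}$ be the union, over all stationary intensities, of the essential ranges of $(s_\eta,w_\eta)$. By Theorem \ref{thm:mono} it is a monotone set, so it is contained in a maximal monotone graph.

\begin{corollary}\label{cor}
Let $\sigma\supset\mathcal S$ be monotone. For every stationary intensity and every $(s',w')\in\sigma$,
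\[
-r\ \ge\ -s'\cdot q+w'\cdot b-a\,s'\cdot w' .
\]
\end{corollary}
\begin{proof}
It suffices to check this for the densities. On $\{a_\eta=0\}$, use \eqref{rain}. On $\{a_\eta>0\}$, Theorem \ref{thm:mono}(i) gives $-r_\eta=a_\eta\,s_\eta\cdot w_\eta$, and the inequality becomes $(s_\eta-s')\cdot(w_\eta-w')\ge0$.
\end{proof}

\section{Hydrodynamics of the front}\label{sec:results}

\subsection{Definitions}
A slope $s_0\in\R^{d-1}$ is \emph{rational} if the hyperplane $\{y=s_0\cdot x\}$ contains a sublattice $\Gamma$ of $\Z^d$ of rank $d-1$. Rational slopes are dense. Fix such $s_0$ and $\Gamma$, and set $\bar y=y-s_0\cdot x$ and $\T=\R^{d-1}/x(\Gamma)$. The coordinates $(x,\bar y)$ identify $\R^d/\Gamma$ with $\T\times\R$.

We run the process $\eta^N_t$ on the cylinder $\mathcal C_N=\Z^d/N\Gamma$, on the set of configurations that differ from $\eta^*=\one_{\{\bar y<0\}}$ at finitely many sites. The \emph{potential energy} is
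\[
\mathcal E(\eta)=\sum_{X\in\mathcal C_N}\bar y(X)\,[\eta(X)-\eta^*(X)]=\sum_{X\in\mathcal C_N}|\bar y(X)|\,|\eta(X)-\eta^*(X)| .
\]
The rescaled configuration is $\rho^N_t(Z)=\eta^N_{N^2t}(\lfloor NZ\rfloor)$ for $Z\in\R^d/\Gamma$. We assume that for some $u_0\in L^2(\T)$ and every $\varphi\in C(\T)$,
\begin{equation}\label{init}
\sup_N\frac{\E\,\mathcal E(\eta^N_0)}{N^{d+1}}<\infty,\qquad
\frac1{N^{d}}\sum_{X}\varphi\Big(\frac{x(X)}N\Big)[\eta^N_0(X)-\eta^*(X)]\to\int_\T\varphi u_0\quad\text{in probability.}
\end{equation}
For instance, $\eta^N_0$ may have a product law with any continuous profile $\rho_0(x,\bar y)$ equal to $1$ far below and to $0$ far above. Then $u_0=\int(\rho_0-\one_{\{\bar y<0\}})\,d\bar y$.

\begin{definition}
Let $\sigma$ be a monotone graph. A \emph{solution} of
\begin{equation}\label{pde}
\partial_tu=\dv\sigma(s_0+\nabla u),\qquad u(0)=u_0,
\end{equation}
on $[0,T]$ is a function $u\in C([0,T];L^2(\T))\cap L^2(0,T;H^1(\T))$ with $u(0)=u_0$, such that $\partial_tu=\dv w$ for some $w\in L^2$ with $w\in\sigma(s_0+\nabla u)$ a.e.
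\end{definition}
There is at most one solution, because monotonicity makes the $L^2$ distance between two solutions nonincreasing.

\subsection{The hydrodynamic limit}
\begin{theorem}\label{thm:hydro}
Suppose that Assumption \ref{ass} holds.

(i) The set $\mathcal S$ is contained in exactly one maximal monotone graph $\sigma$. The set $\sigma(s)$ is nonempty for every $s$, and there are constants $c,C>0$ such that
\begin{equation}\label{coerc}
s\cdot w\ge c\,(|s|^2+|w|^2)-C\qquad\text{for all }w\in\sigma(s).
\end{equation}

(ii) Under \eqref{init}, equation \eqref{pde} has a solution $u$ for all times, and for every $t>0$,
\[
\int_{\T\times\R}\big|\rho^N_t(x,\bar y)-\one_{\{\bar y<u(t,x)\}}\big|\,dx\,d\bar y\longrightarrow0\quad\text{in probability.}
\]
\end{theorem}

\begin{remark}
The same graph $\sigma$ serves for all $s_0$, all $\Gamma$ and all initial data, and the whole sequence converges. We do not claim that every slope belongs to the projection of $\mathcal S$. A macroscopic slope might be realized by a mixture of fronts with other slopes, and the proof allows for this.
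\end{remark}

\section{Examples and a singular limit}\label{sec:ex}

\subsection{The shape of the current-slope relation}
\begin{example}
Let $p$ be nearest-neighbour, with $p(\pm e_i)=D>0$ for $i<d$ and $p(-e_d)-p(e_d)=1$. Use the lattice coordinates. Then $q_i=D\nu(e_i)=-Db_i$ for every stationary intensity. So $\sigma(s)=Ds$, and \eqref{pde} is the heat equation.
\end{example}

\begin{example}\label{ex:lanes}
Let $d=2$ and let $p$ be nearest-neighbour, with $p(e_1)-p(-e_1)=\gamma>0$ and $p(-e_2)-p(e_2)=1$. This is a multilane process with infinitely many lanes. Take $x=X_1+\gamma X_2$ and $y=X_2$, and suppose $\lambda=p(e_2)/p(-e_2)>0$. As in \cite{BL,ABBS2}, the product measure with density $\rho_i=c\lambda^i/(1+c\lambda^i)$ on lane $i$ is invariant for each $c>0$. The sum of its vertical translates is a stationary intensity, with slope $0$ and current $g(c)=\gamma\sum_i\rho_i(1-\rho_i)$. As a function of $\log c$, the sum $g$ is a periodization of $e^t/(1+e^t)^2$, whose Fourier transform has no zero. So $g$ is not constant, and $\sigma(0)$ contains the nondegenerate interval $[-\max g,-\min g]$.
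\end{example}

\begin{example}
In Example \ref{ex:lanes}, take instead $p(-e_1)=p(e_2)=0$. Fronts with a single partly filled lane show that $\sigma(0)\supset[-\gamma/4,0]$. Each half-plane $\{X_2<\beta X_1\}$ with $\beta\ge0$ is frozen, so $\sigma=0$ on $(0,1/\gamma)$. Thus \eqref{pde} can be singular and degenerate at the same time.
\end{example}

\subsection{Many-lane limit}
We consider the model of \cite[Section 4.2]{ABBS2} on $(\Z/N\Z)\times\{0,\dots,n-1\}$. Let $F\in C[0,1]$ be positive on $(0,1)$, with $F(0)=F(1)=0$. In macroscopic time, a particle on lane $i$ jumps one step to the right at rate $4nNF(i/n)$, and to lane $i-1$ at rate $\theta$, subject to exclusion. We assume that $n=n(N)$ and $\theta=\theta(N)$ satisfy
\begin{equation}\label{scales}
n\to\infty,\qquad n/N\to0,\qquad \theta/n^2\to\infty .
\end{equation}
The last condition follows from the second when lane changes are as fast as forward jumps, that is when $\theta$ is of order $nN$. Here we write $\T=\R/\Z$ and $\rho^N_t(x,k)=\eta^N_t(\lfloor Nx\rfloor,\lfloor nk\rfloor)$ for $(x,k)\in\T\times[0,1)$.

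\begin{definition}
A function $u:[0,T]\times\T\to[0,1]$ is an \emph{entropy solution} of \eqref{tv-intro} with datum $u_0$ if there is a function $q$ with $0\le q\le F(u)$ such that
\begin{equation}\label{tv}
\iint\Big\{\beta(u)\partial_t\varphi+\Big[\beta'(u)q-\vartheta\int_0^u\beta''F\Big]\partial_x\varphi\Big\}\,dx\,dt+\int\beta(u_0)\varphi(0,\cdot)\,dx\ge0
\end{equation}
for all convex $\beta\in C^2$, all $\vartheta\in[0,1]$ and all smooth $\varphi\ge0$ with $\varphi(T,\cdot)=0$.
\end{definition}
Linear $\beta$ gives $\partial_tu+\partial_xq=0$. For smooth solutions, \eqref{tv} adds the condition $(q-\vartheta F(u))\partial_xu\le0$. So $q=F(u)$ where $u$ decreases and $q=0$ where $u$ increases, which is \eqref{tv-intro}.

\begin{theorem}\label{thm:many}
For every measurable $u_0:\T\to[0,1]$ there is a unique entropy solution $u$ of \eqref{tv-intro}. Assume \eqref{scales}, and assume that $\rho^N_0\to\one_{\{k<u_0(x)\}}$ in $L^1$, in probability. Then $\rho^N\to\one_{\{k<u(t,x)\}}$ in $L^1([0,T]\times\T\times[0,1))$, in probability.
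\end{theorem}

\begin{remark}
On the line, a nondecreasing profile at rest satisfies \eqref{tv} with $q=0$. A nonincreasing entropy solution of $\partial_tu+\partial_xF(u)=0$ satisfies it with $q=F(u)$. These are the two behaviours found for Riemann data in \cite{ABBS2}. Theorem \ref{thm:many} describes how they interact.
\end{remark}

\section{Proof of Proposition \ref{prop:ent}}\label{sec:p1}

Put $\kappa(z)=\mu(j_z)$. Then $\kappa(z)-\kappa(-z)=\nu(z)$ and $\kappa(z)\le C|z|A$.

\medskip\noindent\emph{Proof of (i).} Let $\Lambda$ be a cube of side $\ell$. For a nonconstant pattern $\omega\in\{0,1\}^\Lambda$, let $f(\omega)=\mu(\eta|_\Lambda=\omega)$. These numbers add up to at most $\ell^dA$. Set $g=f+\varepsilon$ on nonconstant patterns, and $g=K$ on the two constant patterns, where $K>\kappa(z)$ for all $z$ in the support of $p$. By Remark \ref{rk:core}, $\mu(LG)=0$ for $G(\eta)=\log g(\eta|_\Lambda)$. We bound the terms of $\mu(LG)$ from above, as $\varepsilon\to0$.

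A jump from $X$ to $X+z$ inside $\Lambda$ contributes
\[
p(z)\sum_{\omega:\ \omega(X)=1,\ \omega(X+z)=0}f(\omega)\log\frac{g(\omega^{X,X+z})}{g(\omega)} .
\]
We use $v\log(v'/v)\le v'-v-(\sqrt{v'}-\sqrt v)^2$. In the limit, the contribution is at most $p(z)[-\nu(z)-D(X,z)]$, where
\[
D(X,z)=\sum_{\omega:\ \omega(X)=1,\ \omega(X+z)=0}\Big(\sqrt{f(\omega^{X,X+z})}-\sqrt{f(\omega)}\Big)^2 .
\]

A jump by $z$ with exactly one end in $\Lambda$ flips one site of $\omega$. Call the result $\omega'$. The jump contributes $p(z)\sum_\omega v(\omega)\log(g(\omega')/g(\omega))$, where $v(\omega)$ is the measure of the event that $\eta|_\Lambda=\omega$ and the jump is allowed. We have $v\le g$ and $\sum v=\kappa(z)$. Since $\log t\le\log\ell^d+t\ell^{-d}$, the contribution is in the limit at most $p(z)[\kappa(z)\log\ell^d+A+2K]$.

There are $O(\ell^{d-1})$ jumps of the second kind, and $-\sum_zp(z)\nu(z)=a$. Therefore
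\begin{equation}\label{sumD}
\sum_{X,X+z\in\Lambda}p(z)D(X,z)\le a\,\ell^d+O(\ell^{d-1}\log\ell).
\end{equation}
In particular $a\ge0$. By shift invariance it suffices to prove \eqref{hell} for $X=0$. For all but $O(\ell^{d-1})$ sites $X\in\Lambda$, the translate of $E$ by $X$ is a union of nonconstant patterns on $\Lambda$. For such $X$, the triangle inequality in $\ell^2$ gives $(\sqrt{\mu(E)}-\sqrt{\mu(E^{0,z})})^2\le2D(X,z)$. Insert this in \eqref{sumD} and let $\ell\to\infty$.

\medskip\noindent\emph{Proof of (ii).} By Assumption \ref{ass}, the exchanges of $X$ and $X+z$ with $p(z)>0$ generate all finite permutations of $\Z^d$. For $z,z'\ne0$, one such permutation maps $\{j_z=1\}$ to $\{j_{z'}=1\}$. So \eqref{hell} gives $|\sqrt{\kappa(z)}-\sqrt{\kappa(z')}|\le C_{z,z'}\sqrt a$. Since $A=\sum_i[\kappa(e_i)+\kappa(-e_i)]$, we get
\[
\Big|\kappa(z)-\frac A{2d}\Big|\le C_z\sqrt{aA}.
\]
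Now \eqref{cone} follows from $\nu(z)=\kappa(z)-\kappa(-z)$ and $Q=\sum_zp(z)z\kappa(z)$.\qed

\section{Proof of Theorem \ref{thm:mono}}\label{sec:p2}

If $a_\eta>0$ and $a_{\eta'}>0$, then $\nu_\eta(e)>0$ and $\nu_{\eta'}(e)>0$ for every primitive vector $e\in\Z^d$ whose direction is close enough to $-m$. There are countably many such vectors. So we may fix $e$ and prove the theorem on the sets $\{\nu_\eta(e)>0\}$ and $\{\nu_{\eta'}(e)>0\}$. We choose a basis of $\Z^d$ whose last vector is $e$, and we write $X=(\xi,k)\in\Z^{d-1}\times\Z$. The set $\{\xi\}\times\Z$ is called a \emph{column}.

\subsection{Fronts are graphs}
Let $S(\eta)=\sum_{\xi,k}2^{-|\xi|}\alpha(\tau_{(\xi,k)}\eta)$. Let $\Omega$ be the set of $\eta$ such that $S(\eta)<\infty$ and column $0$ is full far below and empty far above. When $S<\infty$, any two columns differ at finitely many heights. So $\Omega$ is shift invariant. On $\Omega$ we define the heights
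\[
h(\xi,\eta)=\sum_k[\eta(\xi,k)-\one_{\{k<0\}}].
\]

\begin{lemma}\label{lem:graph}
We have $\Omega\in\mathcal I$, and $\nu_\eta(e)\le0$ a.e.\ outside $\Omega$. The restriction $\bar\mu$ of $\mu$ to $\Omega\cap\{h(0,\cdot)=0\}$ is finite.
\end{lemma}
\begin{proof}
Let $W$ be the event that the origin is the highest occupied site of column $0$. Then $\mu(W)<\infty$, and the shifts of $W$ by multiples of $e$ are disjoint. Hence $\mu(S\one_W)\le CA$, and $S<\infty$ a.e.\ on $W$. The sets $\Omega\cap W$ and $\Omega\cap\{h(0,\cdot)=0\}$ are both fundamental domains for $\tau_e$ on $\Omega$, so they have the same finite mass. We identify $\bar\mu$ with the quotient of $\one_\Omega\mu$ by $\tau_e$.

We have $LS\le CS$. So if $S(\eta_0)<\infty$, then $S$ stays finite, and finitely many jumps touch a given column in bounded time. Thus the process cannot leave $\Omega$, and $(\one_\Omega\mu)P_t\le\one_\Omega\mu$. The quotients of these two measures by $\tau_e$ have the same finite mass, so the measures are equal. Hence no mass enters $\Omega$, and $\Omega\in\mathcal I$.

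Let $B\in\mathcal I$ be disjoint from $\Omega$. Read column $0$ upwards, and match each pattern $10$ with the next pattern $01$ above it. If there is none, then a shift of $\eta$ lies in $W$, so $S<\infty$ a.e. The column then ends with zeros. It also begins with zeros, because $\eta\notin\Omega$. In that case we match the last $10$ with the lowest $01$. The matching is injective and commutes with $\tau_e$. Therefore $\mu(\one_B\,[\eta(0)-\eta(e)])\le0$.
\end{proof}

\subsection{Fronts are flat}
We now restrict $\mu$ to an invariant set on which $\nu_\eta(e)>0$ and $|\nu_\eta|\le M\nu_\eta(e)$, where $M$ is arbitrary. We normalize $\bar\mu$ to be a probability measure and start the process from it. For a null function $g$, set $\bar g(\xi,\eta)=\sum_kg(\tau_{(\xi,k)}\eta)$. Modulo $\tau_e$, the process is stationary in time and in $\xi$. So $\bar g(\xi,\eta_t)$ is a stationary integrable field. By the Markov property, its invariant events are given by sets of $\mathcal I$ at time $0$. The mean ergodic theorem gives, for compactly supported Riemann integrable $\varphi$, as $R\to\infty$,
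\begin{equation}\label{erg}
\frac1{R^{d+1}}\int_0^{R^2t}\sum_\xi\varphi\Big(\frac\xi R\Big)\bar g(\xi,\eta_{t'})\,dt'\longrightarrow t\,\E[\bar g(0,\eta_0)\,|\,\mathcal I]\int\varphi\qquad\text{in }L^1 .
\end{equation}
For $B\in\mathcal I$ we have $\bar\mu(\one_B\bar g)=\mu(\one_Bg)$. For $g=\eta(0)-\eta(e)$ we have $\bar g=1$. Hence the conditional expectations for $g=\eta(0)-\eta(z)$ and for $g=j$ are $\nu(z)$ and $Q$, where in the rest of this section
\[
(\nu,Q):=(\nu_{\eta_0},Q_{\eta_0})/\nu_{\eta_0}(e).
\]
We write $\hat Q$ for the $\xi$-component of $Q$.

Fix $\delta>0$. We say that column $\xi$ is \emph{good} for a configuration $\eta$ if $\eta(X)=\one_{\{\nu(X)<0\}}$ for all $X$ with $|\nu(X)|>\delta R$ that lie within the range of $p$ from this column.

\begin{lemma}\label{lem:flat}
For all $t\ge0$ and $v\in\R^{d-1}$, the probability that column $\lfloor Rv\rfloor$ is good for $\eta_{R^2t}$ tends to $1$.
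\end{lemma}
\begin{proof}
For smooth compactly supported $\varphi$, let
\[
H(t,\xi)=\frac{h(\xi,\eta_{R^2t})+\nu(\xi,0)}R,\qquad I(t,\varphi)=\frac1{R^{d-1}}\sum_\xi\varphi\Big(\frac\xi R\Big)H(t,\xi).
\]
The increments of $RH$ between neighbouring columns form a stationary integrable field, with conditional mean $0$ given $\mathcal I$. So
\begin{equation}\label{lip}
\E|H(t,\xi)-H(t,\xi')|\le C|\xi-\xi'|/R,\qquad H(0,0)=0 .
\end{equation}
A jump changes $I$ by $O(R^{-d-1})$, and the mean number of jumps that affect $I$ is $O(R^{d+1})$. So the martingale part of $I(t,\varphi)-I(0,\varphi)$ tends to $0$. By \eqref{erg}, its compensator tends to $t\,\hat Q\cdot\int\nabla\varphi=0$. Thus $I(t,\varphi)-I(0,\varphi)\to0$ in $L^1$, boundedly for bounded $t$.

Summation by parts and \eqref{erg} give $\int_0^1I(t,\partial_i\varphi)\,dt\to0$ in $L^1$. Hence $I(0,\varphi)\to0$ whenever $\int\varphi=0$, because such a $\varphi$ is a divergence. If $\varphi$ is a probability density supported in the ball of radius $\varepsilon$, then $\limsup\E|I(0,\varphi)|\le C\varepsilon$ by \eqref{lip}. It follows that $I(t,\varphi)\to0$ for all $t$ and $\varphi$. Using \eqref{lip} once more, $H(t,\lfloor Rv\rfloor)\to0$ in $L^1$.

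Finally, column $\xi$ agrees with $\one_{\{k<h(\xi,\eta_t)\}}$ beyond a finite distance from $h(\xi,\eta_t)$. The law of this distance does not depend on $(t,\xi)$. The lemma follows.
\end{proof}

The variables $\bar j_z(\xi,\eta_t)$ all have the same integrable law. So columns that are not good contribute $o(1)$ in $L^1$ to sums like \eqref{erg}. The same is true for any other family of events whose probabilities tend to $0$ on average, however they depend on the process.

\subsection{Conclusion of the proof}
\emph{Proof of (i).} On $\{a_\eta=0\}$ we have $\nu_\eta=0$, so we only need the case considered above. Let $\psi(X)=\varphi(\xi/R)\chi(\nu(X)/R)$, where $\varphi$ and $\chi$ are smooth with compact support, $\int\varphi=1$, and $\chi(v)=v$ near $0$. By Lemma \ref{lem:flat}, applied with $\delta$ arbitrarily small,
\[
R^{-d}\sum_X\psi(X)[\eta_{R^2}(X)-\eta_0(X)]\to0\quad\text{in }L^1.
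\]
A jump from $X$ to $X+z$ in a good column has $|\nu(X)|\le2\delta R$. For such a jump and small $\delta$,
\[
R\,[\psi(X+z)-\psi(X)]=\varphi(\xi/R)\,\nu(z)+O(\delta).
\]
By \eqref{erg}, letting $R\to\infty$ and then $\delta\to0$, the compensator of the sum above tends to $\nu(Q)$ in $L^1$. Conditioning on $\eta_0$ gives $\nu(Q)=0$.

\medskip\noindent\emph{Proof of (ii).} Construct $\eta'_t$ and $(\nu',Q')$ from $\mu'$ in the same way. Take $\eta_0$ and $\eta'_0$ independent, and run the two processes with the same Poisson clocks. Let $\tilde L$ be the coupled generator. A discrepancy can move or disappear, but it cannot be created. So for finitely supported $\psi\ge0$,
\begin{equation}\label{kato}
\tilde L\sum_X\psi(X)(\eta(X)-\eta'(X))^+\le\sum_{X,z}p(z)\,[\psi(X+z)-\psi(X)]\,J_{X,z},
\end{equation}
where
\[
J_{X,z}=j_z(\tau_X\eta)\one_{\{\eta'(X)=\eta'(X+z)=0\}}-j_z(\tau_X\eta')\one_{\{\eta(X)=\eta(X+z)=1\}} .
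\]
Take $\psi(X)=\varphi(\xi/R)\chi(k/R)$, with $\varphi,\chi\ge0$ smooth and compactly supported and $\varphi(0)>0$. Choose $\chi=1$ on an interval so large that it contains a neighbourhood of the heights of both planes $\{\nu=0\}$ and $\{\nu'=0\}$ over the support of $\varphi$.

Since $\nu(e)=\nu'(e)=1$, the form $\lambda=\nu'-\nu$ depends only on $\xi$. If $\lambda=0$, the slopes are equal and there is nothing to prove. So we work on the event $\{|\lambda|\ge1/M\}$. Consider a column that is good for both processes and has $|\lambda(\xi)|>4\delta R$. At a possible jump of $\eta$ in this column we have $|\nu(X)|\le2\delta R$, so the first indicator in $J_{X,z}$ equals $\one_{\{\lambda(\xi)>0\}}$. At a possible jump of $\eta'$, the second indicator equals $\one_{\{\lambda(\xi)>0\}}$ for the same reason. The other columns give a negligible contribution as $R\to\infty$ and then $\delta\to0$.

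Integrate \eqref{kato} over $[0,R^2]$, divide by $R^d$, and condition on $(\eta_0,\eta_0')$. The left-hand side tends to $0$ by Lemma \ref{lem:flat}. On the right-hand side we apply \eqref{erg} to each process, after approximating the random half-space $\{\lambda>0\}$ by finitely many deterministic ones. We obtain
\[
0\le\int_{\{\lambda>0\}}(\hat Q-\hat Q')\cdot\nabla\varphi\,d\xi=-\frac{\lambda(\hat Q-\hat Q')}{|\lambda|}\int_{\{\lambda=0\}}\varphi .
\]
Thus $(\nu'-\nu)(Q-Q')\le0$. By (i), this reads $\nu'(Q)+\nu(Q')\le0$. That inequality is unchanged if each pair $(\nu,Q)$, $(\nu',Q')$ is multiplied by a positive number. Normalizing so that $a=a'=1$, it becomes $(s-s')\cdot(w-w')\ge0$.\qed

\section{Proof of hydrodynamics: Theorem \ref{thm:hydro}}\label{sec:p3}

Let $\sigma$ be any maximal monotone graph containing $\mathcal S$. We first prove (ii) for this graph. Replacing $y$ by $\bar y$ shifts all slopes by $s_0$ and leaves $q$ unchanged, so we may assume $s_0=0$. Fix $0<t_0<T$. We view configurations on $\mathcal C_N$ as periodic elements of $\Xo$. Define a random measure on $[0,T]\times\T\times\R\times\Xo$ by
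\[
\M_N(\Phi)=\frac1{N^{d-1}}\int_0^T\sum_{X\in\mathcal C_N}\Phi\Big(t,\frac XN,\tau_X\eta^N_{N^2t}\Big)dt .
\]

\subsection{The activity bound}
\begin{lemma}\label{lem:act}
The numbers $A_N=\E\,\M_N(\alpha)$ are bounded.
\end{lemma}
\begin{proof}
The number of sites where $\eta\ne\eta^*$ is at most $CN^d+\mathcal E(\eta)/N$. The total jump rate is at most a constant times this bound, and each jump changes $\mathcal E$ by $O(1)$. So the process does not explode and $A_N<\infty$. Moreover
\begin{equation}\label{energy}
\E\sup_{t\le T}\mathcal E(\eta^N_{N^2t})\le CN^{d+1}(1+A_N),\qquad
\E\,\mathcal E(\eta^N_{N^2T})=\E\,\mathcal E(\eta^N_0)+N^{d+1}\,\E\,\M_N(y(j)).
\end{equation}
For null $G$, Dynkin's formula for $\sum_XG(\tau_X\eta)$ therefore gives $|\E\,\M_N(LG)|\le C_G(1+A_N)/N$. For every configuration we also have
\[
\sum_X[\eta(X)-\eta(X+z)]=N^{d-1}|\T|\,y(z).
\]
Suppose that $A_N\to\infty$ along a subsequence. The marginals of $\E\,\M_N/A_N$ on $\Xo$ then have a limit point, which is a stationary intensity with $A=1$ and $\nu=0$. By \eqref{cone} it has $r=-1/(2d)$. By \eqref{init} and \eqref{energy}, $\E\,\mathcal E(\eta^N_{N^2T})$ is then negative for some $N$. This is impossible.
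\end{proof}

\subsection{Passing to the limit}
\emph{Step one: limiting objects.} Let $\psi(t,x,y)$ be smooth with compact support in $[0,T]\times\T\times\R$, and let $G$ be null. We apply Dynkin's formula to $N^{-d-1}\sum_X\psi(t,X/N)G(\tau_X\eta)$ and to $N^{-d}\sum_X\psi(t,X/N)\eta(X)$. Both sums have jumps of size $O(N^{-d-1})$. By Lemma \ref{lem:act}, the mean number of jumps is $O(N^{d+1})$. So the martingales vanish in the limit. The first sum and its partial derivative in time are $O(1/N)$. Hence, in probability and uniformly in $t$,
\begin{equation}\label{dyn}
\M_N(\psi\,LG)\to0,\qquad
\Big[\int\rho^N\psi\Big]_0^t-\int_0^t\!\!\int\rho^N\partial_t\psi-\M_N(\one_{[0,t]}\,j\cdot\nabla\psi)\to0 .
\end{equation}
By tightness and Skorokhod's representation theorem, every subsequence has a further subsequence along which the following holds almost surely:
\begin{itemize}
\item $\M_N\to\M$ vaguely, and $\rho^N\to\rho$, $\rho^N_0\to\rho_0$ weakly-$*$;
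\item $\M_N(\alpha)$ and $N^{-d-1}\sup_{t\le T}\mathcal E(\eta^N_{N^2t})$ are bounded;
\item the limits in \eqref{init} and \eqref{dyn} hold for a countable dense family of test functions.
\end{itemize}
We fix such a realization. For each Borel set $U\subset[0,T]\times\T\times\R$, the measure $\M(U\times\cdot)$ is a stationary intensity. Its parameters $A,\nu,a,b,q,r$ are finite measures in $U$.

\medskip\noindent\emph{Step two: the limit is a subgraph.} The time integral of the perimeter of $\{\rho^N_t=1\}$ is at most $C\,\M_N(\alpha)$. So mollifying in space at scale $\varepsilon$ changes $\rho^N$ by $O(\varepsilon)$ in $L^1$. By \eqref{dyn}, the mollified functions converge for all but countably many $t$. Hence $\rho^N\to\rho$ in $L^1_{\rm loc}$, and $\rho$ takes values in $\{0,1\}$.

Summation by parts gives $\M(\psi\,[\eta(0)-\eta(z)])=\int\rho\;z\cdot\nabla\psi$. This means that $a=-\partial_y\rho$ and $b=\nabla_x\rho$. Since $a\ge0$, we have $\rho=\one_{\{y<u(t,x)\}}$ for some function $u$. The energy bound gives $u\in L^\infty(0,T;L^2(\T))$.

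From now on we project all measures on $[0,T]\times\T$. Then $a$ is Lebesgue measure and $b=\nabla u$. By \eqref{cone2},
\[
|b(U)|^2+|q(U)|^2\le C\,|U|\,A(U)
\]
for every Borel set $U$. Since $A$ is finite, $b$ and $q$ have densities in $L^2$. Let $w$ be the density of $-q$.

\medskip\noindent\emph{Step three: two energy balances.} Let $\chi$ be a smooth cutoff function equal to $1$ near $0$. Take $\psi=\varphi(t,x)\chi(y/K)$ in the limit of \eqref{dyn}, and let $K\to\infty$. By the energy bound, the mass of $|\rho^N_t-\one_{\{y<0\}}|$ in $\{|y|>K\}$ is $O(1/K)$. Using \eqref{init}, we get $\partial_tu=\dv w$ with initial datum $u_0$. Since $u\in L^2(0,T;H^1)$ and $w\in L^2$, it follows that $u\in C([0,T];L^2)$, that $u(0)=u_0$, and that
\[
\frac d{dt}\,\frac12\int_\T u^2=-\int_\T w\cdot\nabla u .
\]
Next take $\psi=\varphi(t)\,y\,\chi(y/K)$ and let $K\to\infty$. This shows that, on $(0,T)$, the same derivative is the time marginal of $r$. Therefore
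\begin{equation}\label{balance}
-r\big((0,T)\times\T\big)=\int_0^T\!\!\int_\T w\cdot\nabla u .
\end{equation}

\medskip\noindent\emph{Step four: identification of the current.} The Fitzpatrick function of $\sigma$ is
\[
\Phi(s,w)=\sup_{(s',w')\in\sigma}\{s'\cdot w+w'\cdot s-s'\cdot w'\}=s\cdot w-\inf_{(s',w')\in\sigma}(s-s')\cdot(w-w').
\]
By maximality, $\Phi(s,w)\ge s\cdot w$, with equality only if $w\in\sigma(s)$. Apply Corollary \ref{cor} to every Borel set, and take the supremum over a countable dense subset of $\sigma$. This gives the inequalities between measures
\[
-r\ \ge\ \Phi(\nabla u,w)\,dt\,dx\ \ge\ w\cdot\nabla u\,dt\,dx .
\]
By \eqref{balance}, both are equalities on $(0,T)\times\T$. So $w\in\sigma(\nabla u)$ a.e., and $u$ is the solution of \eqref{pde}. In particular $u$ is deterministic and does not depend on the subsequence.

\medskip\noindent\emph{Step five: convergence at time $t_0$.} On $(0,T)\times\T$ the measure $r$ is absolutely continuous. By \eqref{cone2}, so is $A$. Then \eqref{dyn} shows that $\int\rho^N_t\psi$ converges for every $t\in(0,T)$ to a continuous function of $t$. This function equals $\int\one_{\{y<u(t,x)\}}\psi$ for a.e.\ $t$, hence for every $t$. Thus $\rho^N_{t_0}$ converges weakly-$*$ to an indicator function. For functions with values in $[0,1]$, this implies convergence in $L^1_{\rm loc}$. The energy bound controls the tails, and (ii) is proved.

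\subsection{Proof of part (i)}
For each rational slope $s_0$, run the argument above with $\eta^N_0=\eta^*$, so that $u_0=0$. By uniqueness and translation invariance, the solution does not depend on $x$. The field $w$ was constructed without reference to $\sigma$. Choose a Lebesgue point of $w$ and of the density of $A$, and call $w(s_0)$ the value of $w$ there. A maximal monotone graph is closed, so by step four $(s_0,w(s_0))$ lies in every maximal monotone graph containing $\mathcal S$. In the original coordinates $(x,y)$, the densities of $a$, $b$ and $-r$ at this point are $1$, $s_0$ and $s_0\cdot w(s_0)$. So \eqref{cone2} gives \eqref{coerc} for this pair, with constants that do not depend on $s_0$. In particular, $w(\cdot)$ is locally bounded.

For $s\in\R^{d-1}$, let $K(s)$ be the convex hull of the limit points of $w(s_0)$ as $s_0\to s$ along rational slopes. It is a nonempty compact set, and \eqref{coerc} holds on it. Since $\sigma$ is closed with convex values, $K(s)\subset\sigma(s)$. Conversely, let $w\in\sigma(s)$ and let $v$ be a unit vector. Choose rational slopes $s_0\to s$ with $(s_0-s)/|s_0-s|\to v$. Monotonicity gives a point $w'\in K(s)$ with $v\cdot w\le v\cdot w'$. As $v$ is arbitrary, $w\in K(s)$. Hence $\sigma=K$, which proves (i).\qed

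\section{Proof of the many-lane limit: Theorem \ref{thm:many}}\label{sec:p4}

We write sites as $(\xi,i)$, and we let $h(\xi)$ be the number of particles in column $\xi$.

\medskip\noindent\emph{Step one: the current flows at the top of the columns.} A \emph{defect} is an occupied site just above an empty one. Let $D$ be the number of defects. There are at most $n^2N$ lane changes in total, and they occur at rate $\theta D$. By \eqref{scales},
\begin{equation}\label{def}
\E\int_0^TD\,dt\le n^2N/\theta=o(N).
\end{equation}
Call a possible jump from $(\xi,i)$ to $(\xi+1,i)$ \emph{regular} if the occupied sites of the two columns are exactly $\{0,\dots,i\}$ and $\{0,\dots,i-1\}$. There are two kinds of irregular jumps.

In the first kind, $(\xi,i+1)$ is occupied or $(\xi+1,i-1)$ is empty. Such a jump creates a defect. Defects disappear at total rate at most $C(nN+\theta)D$, and at most $nN$ remain at time $T$. So the mean number of these jumps is at most $C(nN+\theta)n^2N/\theta+nN=o(nN^2)$.

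In the second kind, the particle is at the top of a vertical run of particles, and one of the two columns has a defect. At any time there are at most $4D$ such possible jumps. By \eqref{def}, their mean number is also $o(nN^2)$.

The macroscopic current counts jumps in units of $nN^2$, so irregular jumps are negligible. Put $J(\xi)=4F(i/n)$ if a regular jump from $(\xi,i)$ is possible, and $J(\xi)=0$ if there is none. In the first case $i=h(\xi)-1$. Each lane contains as many patterns $01$ as $10$, so we also get
\begin{equation}\label{hor}
\E\int_0^T\sum_{\xi,i}F(i/n)\,|\eta_t(\xi+1,i)-\eta_t(\xi,i)|\,dt=O(N).
\end{equation}
Along a subsequence, there are probability measures $Y_{t,x}$ on $[0,1]$ and a function $q(t,x,u)$, with $0\le q\le4F(u)$, such that for continuous $\varphi$ and $\varphi_1$,
\[
\frac1N\E\int_0^T\sum_\xi(\varphi+J(\xi)\varphi_1)\Big(t,\frac\xi N,\frac{h(\xi)}n\Big)dt\to\iiint(\varphi+q\varphi_1)\,Y_{t,x}(du)\,dx\,dt .
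\]

\medskip\noindent\emph{Step two: $q\le F(u)$.} This is clear for $u\in\{0,1\}$. Let $\varphi\ge0$ be smooth and compactly supported in $\{0<u<1\}$. Extend configurations to $\Z^2$, periodically in $\xi$, full below and empty above. Consider the measures
\[
G\mapsto\frac1N\E\int_0^T\sum_{\xi,i}\varphi\Big(t,\frac\xi N,\frac in\Big)G(\tau_{(\xi,i)}\eta_t)\,dt .
\]
By \eqref{def} and \eqref{hor}, they have a shift-invariant limit point $\mu$ with $\mu(\alpha)<\infty$. By step one, $\mu$ gives no mass to configurations with a defect, and
\[
\mu(j_{e_2})=\iiint\varphi\,dY\,dx\,dt,\qquad\mu(j_{e_1})=\iiint\varphi\,\frac q{4F}\,dY\,dx\,dt .
\]
For null $G$, apply Dynkin's formula to $(nN^2)^{-1}\sum_{\xi,i}(\varphi/4F)\,G(\tau_{(\xi,i)}\eta)$. This sum and its partial derivative in time are $O(1/N)$, and lane changes contribute $O(n/N)$. So $\mu$ is a stationary intensity for the kernel $p=\one_{\{e_1\}}$. Summation by parts in $\xi$ gives $\nu(e_1)=\lim O(n/N)=0$. By Proposition \ref{prop:ent}(i), $\mu$ is invariant under finite permutations of the sites of any one lane.

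Let $C_i$ be the event that lane $i$ is not constant. Since no permutation produces a defect, lane $i-1$ is full and lane $i+1$ is empty a.e.\ on $C_i$. Therefore
\[
\mu(C_0)=\mu(C_0,\ \eta(0)=1)+\mu(C_1,\ \eta(e_2)=0)\le\mu(j_{e_2}).
\]
On $C_0$, lane $0$ is exchangeable under a finite measure. By de Finetti's theorem, $\mu(j_{e_1})\le\mu(C_0)/4$. Thus $\mu(j_{e_1})\le\mu(j_{e_2})/4$ for every $\varphi$, which gives $q\le F(u)$.

\medskip\noindent\emph{Step three: entropy inequalities.} Write $\vartheta=4\varrho(1-\varrho)$ with $\varrho\in[0,1/2]$. For a lane $l$, let $\eta'$ be the stationary process in which lower lanes are full, higher lanes are empty, and lane $l$ is Bernoulli with density $\varrho$. Couple it with $\eta$. Inequality \eqref{kato} remains valid with lane-dependent rates. We use it with $\psi=\varphi(t,\xi/N)/(nN)$, for which lane changes do not contribute to the right-hand side. We multiply by $\beta''(l/n)/n$ and sum over $l$.

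In a column without defects, the number of sites where $\eta>\eta'$ is $(h-l)^++O(1)$. The first term of $J_{X,z}$, summed over the lanes with the weights $4F(i/n)$, gives $J(\xi)\one_{\{h(\xi)>l\}}$. The errors come from irregular jumps, which are negligible, and from jumps on lane $l$, which contribute $O(1/n)$ by \eqref{hor}. The second term gives
\[
4F(l/n)\,\eta(\xi,l)\,\eta(\xi+1,l)\;\eta'(\xi,l)\,(1-\eta'(\xi+1,l)).
\]
By \eqref{hor}, up to an error $O(\ell/n)$ we may treat $\eta(\cdot,l)$ as constant on blocks of a fixed length $\ell$. The law of large numbers for $\eta'$ on these blocks, with $\ell\to\infty$ after $N\to\infty$, replaces this term by $\vartheta F(l/n)\one_{\{h(\xi)>l\}}$.

In the limit we obtain an entropy inequality with entropy $\int\beta''(k)(u-k)^+dk$ and flux $\int_0^u\beta''(k)[q-\vartheta F(k)]\,dk$. Conservation of mass supplies the linear part of $\beta$. So \eqref{tv} holds, with the integrand in braces averaged against $Y_{t,x}(du)$. We call such a pair $(Y,q)$, with $0\le q\le F(u)$, a \emph{measure-valued solution}.

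\medskip\noindent\emph{Step four: uniqueness.} We follow the doubling method of \cite{Kr,DP}. Let $(Y,q)$ and $(Y',q')$ be measure-valued solutions with the same datum. Let $\beta_\delta$ be smooth, convex and even, with $\beta_\delta(v)=|v|$ for $|v|\ge\delta$. For fixed $(t',x',u')$, use the inequality for $(Y,q)$ with $\beta=\beta_\delta(\cdot-u')$ and $\vartheta=q'/F(u')$, where $0/0=0$. Up to an additive constant, the flux is
\[
\beta_\delta'(u-u')\,q-\vartheta\int_{u'}^u\beta''_\delta(k-u')F(k)\,dk=\beta'_\delta(u-u')(q-q')+o(1)
\]
as $\delta\to0$, uniformly, because $F$ is continuous. Exchanging the two solutions gives the same leading term. We add the two inequalities, with a test function that depends on $(x,x')$ only through $x-x'$. The leading flux terms cancel. Let $\delta\to0$, and then let the test function concentrate on $\{t=t',\,x=x'\}$. This shows that
\[
\Delta(t)=\int_\T\iint|u-u'|\,Y_{t,x}(du)\,Y'_{t,x}(du')\,dx
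\]
is essentially nonincreasing on $(0,T)$.

As $t\to0$ outside a null set, $\int u\,dY_{t,\cdot}$ tends weakly to $u_0$, by the conservation law. The inequality with $\beta=u^2$ gives $\iint u^2\,dY_{t,x}\,dx\le\int u_0^2$. Hence $\iint|u-u_0(x)|^2\,dY_{t,x}\,dx\to0$, and the same holds for $Y'$. So $\Delta=0$ a.e.

It follows that $Y=Y'=\delta_{u(t,x)}$ for a single function $u$, which is the unique entropy solution. Since the limit $Y$ is a Dirac mass, $h/n\to u$ in $L^1$, in mean, along the whole sequence. By \eqref{def}, columns with defects are negligible, and the theorem follows.\qed

\end{document}
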